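\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\aut}[1]{\mathrm{Aut}(#1)}
\newcommand{\sym}[1]{\mathrm{Sym}(#1)}
\newcommand{\alt}[1]{\mathrm{Alt}(#1)}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}

\title{On vertex stabilisers in symmetric lattices in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Kazhdan--Margulis theorem fails for irreducible lattices in a product of two regular trees. For all valencies at least four, the covolumes of the uniform irreducible lattices which act symmetrically on both trees are dense in $(0,\infty)$. For valencies at least seven this holds among the lattices with dense projections in one fixed product of virtually simple groups. We also construct lattices whose projections are dense in the full automorphism groups of the two trees.
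\end{abstract}

\section{Introduction}

Write $\Gamma_d$ for the tree of valency $d$. A subgroup of $\aut{\Gamma_d}$ is \emph{symmetric} if it is transitive on ordered pairs of adjacent vertices. Its \emph{local action} is the permutation group which a vertex stabiliser induces on the edges at that vertex. Morgan \cite{Mor} proved that there are 25 discrete symmetric groups on $\Gamma_5$, and their vertex stabilisers have order at most $23040$. We ask whether a bound of this kind holds on a product of two trees.

Let $\Delta=\Gamma_{d_1}\times\Gamma_{d_2}$. A subgroup $G$ of $\aut{\Gamma_{d_1}}\times\aut{\Gamma_{d_2}}$ is a \emph{lattice} if its vertex stabilisers are finite and its \emph{covolume}
\[
\vol(G)=\sum_z \frac{1}{|G_z|}
\]
is finite, where $z$ runs over representatives of the orbits on the vertices of $\Delta$. The lattice is \emph{uniform} if there are finitely many orbits, and \emph{irreducible} if neither of its projections is discrete. Let $U_d\leq\aut{\Gamma_d}$ be the universal group of Burger and Mozes \cite{BM1} with local action $\alt{d}$. For $d\geq4$ it has a simple subgroup of index two.

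\begin{thm}\label{thm:one}
Let $d_1,d_2\geq4$.
\begin{itemize}
\item[(i)] The covolumes of the uniform irreducible lattices whose projections are symmetric, with local actions $\sym{d_1}$ and $\sym{d_2}$, are dense in $(0,\infty)$.
\item[(ii)] If $d_1,d_2\geq7$, then the covolumes of the uniform lattices in $U_{d_1}\times U_{d_2}$ with dense projections are dense in $(0,\infty)$.
\end{itemize}
\end{thm}

A uniform lattice cannot project densely to $\aut{\Gamma_{d_1}}$. Indeed, its stabiliser of a vertex of $\Gamma_{d_1}$ is finitely generated, while a vertex stabiliser in $\aut{\Gamma_{d_1}}$ is not topologically finitely generated (see \cite{BM2}). Our second result shows that non-uniform lattices can do so. We know of no earlier examples.

\begin{thm}\label{thm:two}
If $d_1,d_2\geq5$, then $\aut{\Gamma_{d_1}}\times\aut{\Gamma_{d_2}}$ contains a lattice with dense projections. If $d_1,d_2\geq8$, then the covolumes of such lattices are dense in $(0,\infty)$.
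\end{thm}

In a connected semisimple Lie group without compact factors, the covolumes of lattices are bounded away from zero, by the theorem of Kazhdan and Margulis \cite{KM}. In higher rank, a theorem of Wang \cite{Wang} gives only finitely many conjugacy classes of irreducible lattices of bounded covolume. Both statements fail in our setting.

\begin{cor}\label{cor:km}
Let $d\geq7$ and $\varepsilon>0$. Then $U_d\times U_d$ contains infinitely many pairwise non-isomorphic uniform lattices with dense projections and covolume less than $\varepsilon$.
\end{cor}

On a single tree, a lower bound for the covolume of an edge-transitive lattice is an upper bound for the order of a stabiliser. The first such bounds are those of Tutte \cite{Tutte} and Goldschmidt \cite{Gold}. The conjecture for prime valencies in \cite{Djok}, which motivates \cite{Mor}, is a form of the Goldschmidt--Sims conjecture. Bass and Kulkarni \cite{BK} showed that some hypothesis of this kind is needed.

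For a product of trees, the earlier results point towards finiteness. Glasner \cite{Glas} proved a two-dimensional version of the Goldschmidt--Sims conjecture: for prime valencies, there are finitely many conjugacy classes of irreducible lattices which are transitive on squares. Burger and Mozes \cite{BM3} proved an analogue of another theorem of Wang, on the finiteness of the set of overlattices. The closest result to ours is due to Caprace and Le Boudec \cite{CLB}. For a class of products $H$ which includes $U_d\times U_d$, and for each compact $C\subseteq H$, they bound from below the covolumes of the lattices $G$ with dense projections such that $H=GC$. This leaves the question of whether the bound can be made independent of $C$. Theorem \ref{thm:one} shows that it cannot.

The lattices of Theorem \ref{thm:one} come from finite square complexes with $O(m^2)$ vertices and at least $2^m$ automorphisms. On one tree, such automorphisms can be had by interchanging parallel edges. In a product, an interchange spreads along a whole wall, and a lattice with symmetric projections has only one wall in each direction. We stop the spreading by letting horizontal and vertical walls end on one another, as the lines do in the classical Pythagorean tiling of the plane by squares of two sizes.

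Several of our tools are borrowed. Square complexes covered by products of trees were developed by Wise \cite{Wise} and by Burger and Mozes \cite{BM2}. Labels which are involutions appear in \cite{Radu}, and the device of altering a few squares among many commuting ones appears in \cite{LLM}. We start from a left-right Cayley complex in the sense of \cite{DELLM}. Our method does not reach valency three, and in Theorem \ref{thm:one}(i) we do not identify the closures of the projections.

Section \ref{sec:pre} sets up the correspondence between lattices and systems of squares. The automorphisms are constructed in Section \ref{sec:sym}. Sections \ref{sec:uni} and \ref{sec:non} deal with uniform and non-uniform lattices, and the results are assembled in Section \ref{sec:proofs}. Everything said about the first tree has a counterpart for the second, obtained by exchanging the words horizontal and vertical.

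\section{Preliminaries}\label{sec:pre}

Let $A$ and $B$ be sets of $d_1$ \emph{horizontal} and $d_2$ \emph{vertical labels}. These sets are disjoint, although we often give a horizontal and a vertical label the same name. Suppose that each label $a$ acts on a set $V$ by a permutation $u\mapsto u\cdot a$ of order at most two, and that the labels generate a transitive group. A label which acts trivially is a \emph{loop}.

A \emph{square} is a tuple $(u;a,b;a',b')$ with $u\in V$, $a,a'\in A$, $b,b'\in B$ and $u\cdot a\cdot b'=u\cdot b\cdot a'$. Here $a$ and $b$ are the sides at the corner $u$, and $a'$ and $b'$ are the sides opposite them. The square is \emph{commuting} if $a'=a$ and $b'=b$. A \emph{square system} is a set $\cS$ of squares such that
\begin{itemize}
\item[(S1)] each triple $(u;a,b)$ begins exactly one member of $\cS$;
\item[(S2)] if $(u;a,b;a',b')\in\cS$, then $(u\cdot a;a,b';a',b)\in\cS$ and $(u\cdot b;a',b;a,b')\in\cS$.
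\end{itemize}
For fixed $u$ and $b$, the map $a\mapsto a'$ is a permutation of $A$ by (S2). We call it the \emph{holonomy} of the vertical edge $(u,b)$. The holonomy of a vertical walk is the composite of the holonomies of its edges.

A \emph{labelling} $f$ of $\Delta$ assigns an element of $V$ to each vertex and a label to each edge. We require that each label occurs exactly once at each vertex, that $f(z')=f(z)\cdot a$ when $z$ and $z'$ are joined by an edge labelled $a$, and that each square of $\Delta$ reads as a member of $\cS$.

\begin{lem}\label{lem:dev}
Let $z=(x_0,y_0)$ be a vertex of $\Delta$ and let $u\in V$. Any pair of proper edge colourings, of $\Gamma_{d_1}\times\{y_0\}$ by $A$ and of $\{x_0\}\times\Gamma_{d_2}$ by $B$, extends to a unique labelling with $f(z)=u$.
\begin{proof}
The colourings determine $f$ on the two axes. Each edge off the axes is a far side, as seen from $z$, of exactly one square, and each vertex off the axes is the far corner of exactly one square. Take the squares in order of distance from $z$. At each step (S1) dictates the two far sides and the far corner, and (S2) shows that the square reads correctly from every corner. If $y\neq y_0$ and $y^-$ is the neighbour of $y$ towards $y_0$, then the horizontal labels at $(x,y)$ are the images of those at $(x,y^-)$ under a holonomy. By induction they are distinct. The same holds for the vertical labels.
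\end{proof}
\end{lem}

A \emph{symmetry} $\pi$ of $\cS$ consists of a permutation of $V$ and, for each $u\in V$, a permutation $\pi_u$ of the labels which preserves $A$ and $B$. We require that $\pi(u\cdot a)=\pi(u)\cdot\pi_u(a)$ and $\pi_{u\cdot a}(a)=\pi_u(a)$ for every label $a$, and that $\pi$ preserves $\cS$. Fix a labelling $f$. Then $\pi\circ f$ is again a labelling. For a group $P$ of symmetries, put
\[
G(\cS,P)=\{g\in\aut{\Gamma_{d_1}}\times\aut{\Gamma_{d_2}}\mid f\circ g=\pi\circ f\text{ for some }\pi\in P\}.
\]

\begin{prop}\label{prop:group}
Let $G=G(\cS,P)$, let $z=(x,y)$ be a vertex of $\Delta$ and let $u=f(z)$.
\begin{itemize}
\item[(i)] The $G$-orbits on the vertices of $\Delta$ correspond to the $P$-orbits on $V$, and $G_z\cong P_u$.
\item[(ii)] If $P$ and the vertical labels together act transitively on $V$, then $G$ is transitive on the vertices of $\Gamma_{d_1}$.
\item[(iii)] Identify the edges of $\Gamma_{d_1}$ at $x$ with $A$, using the labels at $z$. The group induced on them by $G_x$ consists of the permutations $h^{-1}\pi_u$, where $\pi\in P$ and $h$ is the holonomy of a vertical walk from $u$ to $\pi(u)$.
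\end{itemize}
\begin{proof}
Suppose that $f(z')=\pi(u)$. Exactly one pair $g$ of tree automorphisms sends $z$ to $z'$ and makes $f\circ g$ agree with $\pi\circ f$ on the axes through $z$. By Lemma \ref{lem:dev}, $f\circ g=\pi\circ f$. Since $f$ maps onto $V$, the element $g$ determines $\pi$. This gives (i), and (ii) follows.

The element $g$ fixes $x$ exactly when $z'$ is joined to $z$ by a vertical path. Let $h$ be the holonomy of this path. Then $g$ sends the edge labelled $a$ at $z$ to the edge labelled $\pi_u(a)$ at $z'$, which is parallel to the edge labelled $h^{-1}\pi_u(a)$ at $z$. This gives (iii).
\end{proof}
\end{prop}

We use two operations on square systems. Each is applied only where the squares to be replaced are commuting, and each visibly preserves (S1) and (S2).

\emph{Twisting.} Let $(u,b)$ be a vertical edge and let $\sigma$ be an involution on the set of horizontal loops. For $w\in\{u,u\cdot b\}$ and each loop $\ell$ moved by $\sigma$, replace $(w;\ell,b;\ell,b)$ by $(w;\ell,b;\sigma(\ell),b)$. This multiplies the holonomy of the edge by $\sigma$ and changes no other holonomy. Horizontal edges are twisted in the same way.

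\emph{Switching.} Let $Y$ be a pair of points which are interchanged both by a horizontal label $c$ and by a vertical label $c$. Let $\ell$ name a loop in each direction, and let $a\mapsto\bar a$ be the transposition $(c\ \ell)$. For $w\in Y$ and $a,b\in\{c,\ell\}$, replace $(w;a,b;a,b)$ by $(w;a,b;\bar a,\bar b)$. This is a square, because exactly two of its sides are labelled $c$. The holonomy of each edge labelled $c$ or $\ell$ at a point of $Y$ is multiplied by $(c\ \ell)$.

We quote two results. The first is a case of the work of Trofimov and Weiss \cite{TW}; for $d=5$ it also follows from \cite{Mor}. The second is \cite[Propositions 3.2.2 and 3.3.1]{BM1}.

\begin{thm}\label{thm:tw}
For each $d\geq4$ there is an integer $R$ with the following property. In a discrete symmetric subgroup of $\aut{\Gamma_d}$ with local action $\alt{d}$ or $\sym{d}$, only the identity fixes a ball of radius $R$ pointwise.
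\end{thm}

\begin{thm}[Burger--Mozes]\label{thm:bm}
Let $d\geq6$. A closed, non-discrete, vertex-transitive subgroup of $\aut{\Gamma_d}$ with local action $\alt{d}$ is conjugate to $U_d$.
\end{thm}

\section{A square system with many symmetries}\label{sec:sym}

Fix $n\in\{2,3\}$ and an even integer $t\geq30$. Put $N=t^2+1$ and
\[
D=\langle r,s\mid r^N,\ s^2,\ (rs)^2\rangle .
\]
In each direction we take labels $p_\alpha$ for $\alpha\in\Z/n$, and one further label $q$. They act on $D$ as follows:
\[
\begin{array}{lll}
\text{horizontally,}& u\cdot p_\alpha=su,& u\cdot q=rsu;\\
\text{vertically,}& u\cdot p_\alpha=us,& u\cdot q=usr^t.
\end{array}
\]
Since $t$ is prime to $N$, the horizontal edges and the vertical edges each form a single cycle through $D$, if we ignore multiplicities. Left and right multiplication commute, so the commuting squares form a square system. We shall alter some of them.

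For $i\in\Z/N$ put $e_i=\{r^i,sr^i\}$ and $f_i=\{r^i,r^is\}$. These are the ends of the horizontal and of the vertical edges labelled $p_\alpha$. The vertical labels $p_\alpha$ and $q$ send $e_i$ to $e_{-i}$ and $e_{t-i}$ respectively. The horizontal labels $p_\alpha$ and $q$ send $f_i$ to $f_{-i}$ and $f_{1-i}$ respectively.

For $i\neq0$ the set $Q_i=e_i\cup e_{-i}=f_i\cup f_{-i}$ has four points, as $N$ is odd. A square on $Q_i$ whose sides all have type $p$ is described by the subscripts $\alpha_i,\alpha_{-i}$ of its labels on $e_i,e_{-i}$ and the subscripts $\beta_i,\beta_{-i}$ of its labels on $f_i,f_{-i}$.

For $k\in\Z/N$ consider the two arithmetic progressions
\[
H_k=\{k+j\mid0\leq j\leq t+1\},\qquad W_k=\{k+1+jt\mid0\leq j\leq t+1\}.
\]
The ends of $H_k$ are $k$ and $k+t+1$. Since $t^2=-1$, the ends of $W_k$ are $k+1$ and $k+t$. The whole construction rests on the following observation:
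\begin{equation}\label{eq:ends}
\text{each end of either progression is an interior term of the other.}
\end{equation}
Indeed, $k+t+1$ and $k$ are the terms of $W_k$ with $j=1$ and $j=t$.

\begin{lem}\label{lem:K}
There is a set $K\subseteq\Z/N$ with $|K|\geq t/10$ such that the $2|K|$ sets $H_k$, $-H_k$ with $k\in K$ are pairwise disjoint, and so are the $2|K|$ sets $W_k$, $-W_k$.
\begin{proof}
Two progressions with $t+2$ terms and the same difference meet in at most $2t+3$ relative positions. As $N$ is odd, it follows that at most $4t+6$ values of $k$ make $H_k$ meet $-H_k$ or $W_k$ meet $-W_k$. Choose the elements of $K$ one at a time from the remaining values. Each choice rules out at most $8t+12$ values. Hence we obtain at least $(t^2-4t-5)/(8t+12)\geq t/10$ elements.
\end{proof}
\end{lem}

Fix such a set $K$. For $k\in K$ put
\begin{align*}
E_k&=\{e_i\mid i\in W_k,\ i\neq k+1\}\cup\{e_{-i}\mid i\in W_k,\ i\neq k+t\},\\
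F_k&=\{f_i\mid i\in H_k,\ i\neq k\}\cup\{f_{-i}\mid i\in H_k,\ i\neq k+t+1\}.
\end{align*}
These sets are pairwise disjoint, and none contains $e_0$ or $f_0$. The set $E_k$ is invariant under $e_i\mapsto e_{t-i}$. It contains both or neither of $e_i$ and $e_{-i}$, unless $i$ or $-i$ is an end of $W_k$, in which case it contains exactly one. The same holds for $F_k$, with $f_i\mapsto f_{1-i}$ and the ends of $H_k$.

For each $k\in K$ we change the squares of type $p$ on four of the sets $Q_i$, which we call \emph{junctions}.
\begin{itemize}
\item If $e_i\in E_k$ and $e_{-i}\notin E_k$, we use on $Q_i$ the squares with $\beta_i=\beta_{-i}$ and $\alpha_i=\alpha_{-i}+\beta_i$.
\item If $f_i\in F_k$ and $f_{-i}\notin F_k$, we use on $Q_i$ the squares with $\alpha_i=\alpha_{-i}$ and $\beta_i=\beta_{-i}+\alpha_i$.
\end{itemize}
The $4|K|$ junctions are distinct, by (\ref{eq:ends}) and Lemma \ref{lem:K}. At a junction any two adjacent sides determine the other two. So we obtain a square system, which we denote by $\cS_t$.

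Let $x_k$ fix every point of $D$, add $1$ to the subscripts of the labels $p_\alpha$ on the members of $E_k\cup F_k$, and fix all other labels.

\begin{prop}\label{prop:sym}
Each $x_k$ is a symmetry of $\cS_t$, and together they generate a group $P\cong(\Z/n)^{|K|}$. Every holonomy of $\cS_t$ is a power of the cycle $(p_0\ \dots\ p_{n-1})$. This cycle occurs in both directions, and the edges labelled $p_0$ or $q$ have trivial holonomy.
\begin{proof}
Away from its own four junctions, $x_k$ treats opposite sides of a square alike, so it preserves the commuting squares there. At a junction $Q_i$ belonging to $k'\neq k$, one of $i$ and $-i$ lies in $H_{k'}\cap W_{k'}$. Hence neither lies in $H_k\cup W_k$, and $x_k$ changes none of the four sides.

Now let $Q_i$ be a junction of the first kind belonging to $k$. By (\ref{eq:ends}), both $f_i$ and $f_{-i}$ lie in $F_k$. So $x_k$ adds $1$ to $\alpha_i$, $\beta_i$ and $\beta_{-i}$, and fixes $\alpha_{-i}$. This preserves the two defining equations. The second kind is similar.

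The $x_k$ have order $n$ and disjoint supports, which gives the structure of $P$. The holonomies can be read from the defining equations.
\end{proof}
\end{prop}

We also need two places at which to switch. Put $Y_1=\{1,s\}$. Its points are interchanged by $p_0$ in both directions, and $P$ fixes all labels at these points. Let $i$ satisfy $2i=t+1$ in $\Z/N$, and put $Y_2=\{r^i,r^{1-i}s\}$. Since $rs\,r^i=r^i\,sr^t$, the points of $Y_2$ are interchanged by $q$ in both directions. As $i\neq0,1$, the sets $Y_1$ and $Y_2$ are disjoint.

\section{The uniform case}\label{sec:uni}

Throughout this section $t$ is sufficiently large in terms of $d_1$ and $d_2$. We treat two cases together. In the \emph{symmetric case}, $n=2$ and $d_1,d_2\geq4$. In the \emph{alternating case}, $n=3$ and $d_1,d_2\geq7$.

Add to $\cS_t$ horizontal loops $\ell_1,\dots,\ell_{m_1}$ and vertical loops $\ell_1,\dots,\ell_{m_2}$, where $m_i=d_i-n-1$. All new squares are commuting. We then make the following changes, each in both directions.

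In the symmetric case, switch $p_0$ with $\ell_1$ on $Y_1$, and switch $q$ with $\ell_1$ on $Y_2$. For each remaining loop $\ell_i$, twist an edge labelled $\ell_1$ in the other direction by $(\ell_1\ \ell_i)$.

In the alternating case, switch $p_0$ with $\ell_1$ on $Y_1$, and twist each edge labelled $p_0$ or $\ell_1$ at a point of $Y_1$ by $(\ell_2\ \ell_3)$. Switch $q$ with $\ell_2$ on $Y_2$, and twist each edge labelled $q$ or $\ell_2$ at a point of $Y_2$ by $(\ell_1\ \ell_3)$. For each loop $\ell_i$ with $i\geq4$, twist an edge labelled $\ell_1$ in the other direction by $(\ell_1\ \ell_i)(\ell_2\ \ell_3)$.

In each case the twists which involve the further loops $\ell_i$ are made at distinct points outside $Y_1\cup Y_2$. No square is changed twice, and $P$ fixes every label in every changed square. So we obtain a square system $\cS$ on which $P$ still acts. Its non-trivial holonomies are listed in Table \ref{table:hol}.

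\begin{table}[ht]
\begin{center}
\begin{tabular}{c|c|c}
\hline\hline
Place & Symmetric case & Alternating case\\ \hline\hline
Junctions & $(p_0\ p_1)$ & $(p_0\ p_1\ p_2)^{\pm1}$\\ \hline
$Y_1$ & $(p_0\ \ell_1)$ & $(p_0\ \ell_1)(\ell_2\ \ell_3)$\\ \hline
$Y_2$ & $(q\ \ell_1)$ & $(q\ \ell_2)(\ell_1\ \ell_3)$\\ \hline
Other twists & $(\ell_1\ \ell_i)$, $i\geq2$ & $(\ell_1\ \ell_i)(\ell_2\ \ell_3)$, $i\geq4$
\end{tabular}
\caption{The non-trivial holonomies of $\cS$.}\label{table:hol}
\end{center}
\end{table}

Let $P_0$ be any subgroup of $P$ and put $G=G(\cS,P_0)$. By Proposition \ref{prop:group}(i), $G$ is a uniform lattice and
\begin{equation}\label{eq:vol}
\vol(G)=\frac{2(t^2+1)}{|P_0|}.
\end{equation}

\begin{lem}\label{lem:local}
Both projections of $G$ are symmetric. The local action on $\Gamma_{d_i}$ is $\sym{d_i}$ in the symmetric case and $\alt{d_i}$ in the alternating case.
\begin{proof}
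The vertical edges labelled $p_0$ and $q$ connect $D$, so $G$ is transitive on the vertices of $\Gamma_{d_1}$. These edges have trivial holonomy, except for the switched edges on $Y_1$ and $Y_2$. A switched edge has the same holonomy as the switched loop at either of its ends, and this holonomy is an involution. Hence any two points of $D$ are joined by a vertical walk with trivial holonomy. By Proposition \ref{prop:group}(iii), the local action $L$ is generated by the permutations in Table \ref{table:hol}. The group $P_0$ contributes nothing further.

In the symmetric case these are transpositions which generate a transitive group, so $L=\sym{d_1}$.

In the alternating case they are all even. Call two labels equivalent if they are equal or if some $3$-cycle in $L$ moves both. This is an $L$-invariant equivalence relation, and $L$ contains the alternating group on each class. One class contains $p_0$, $p_1$ and $p_2$. The involutions in the table fix $p_1$, so they preserve this class. It therefore contains $\ell_1$, $\ell_3$, $\ell_2$, $q$ and all the remaining loops. Hence $L=\alt{d_1}$.
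\end{proof}
\end{lem}

\begin{lem}\label{lem:irr}
The lattice $G$ is irreducible.
\begin{proof}
Since $G$ has finite index in $G(\cS,P)$, we may assume that $P_0=P$. Let $R$ be given by Theorem \ref{thm:tw} for $d_1$, and fix a vertex $z=(x,y)$ of $\Delta$. At most $2R+1$ points of $D$ lie within horizontal distance $R$ of $f(z)$, and each lies in just one of the sets $e_i$. As $t$ is large, $|K|>2R+1$. So for some $k\in K$ no member of $E_k$ contains any of these points.

Let $g\in G_z$ correspond to $x_k$. Then $g$ fixes the ball of radius $R$ about $x$ pointwise. But every point of $D$ occurs in the row $\Gamma_{d_1}\times\{y\}$, so $g$ moves some edge of this row. By Lemma \ref{lem:local} and Theorem \ref{thm:tw}, the first projection is not discrete. The same argument applies to the second.
\end{proof}
\end{lem}

\section{The non-uniform case}\label{sec:non}

We shall recognise the full automorphism group of a tree as follows.

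\begin{lem}\label{lem:dense}
Let $H\leq\aut{\Gamma_d}$ be vertex-transitive with local action $\sym{d}$. Suppose that for each $R\geq1$ some element of $H$ fixes a ball of radius $R$ pointwise and induces a single transposition on the concentric sphere of radius $R+1$. Then $H$ is dense.
\begin{proof}
We show by induction that, for each vertex $v$, the group $H_v$ induces every automorphism of the ball of radius $R$ about $v$. This is given for $R=1$. Assume it for $R$, and let $w$ be at distance $R$ from $v$. Call the neighbours of $w$ at distance $R+1$ from $v$ its children.

Apply the inductive hypothesis at the neighbour of $v$ in the direction of $w$. It shows that the stabiliser of $v$ and $w$ induces the full symmetric group on the children of $w$. Also $H_v$ is transitive on the possible vertices $w$. So the conjugates in $H_v$ of the given element induce every transposition of two children of every such $w$. These transpositions generate the group of all automorphisms of the ball of radius $R+1$ which fix the ball of radius $R$.
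\end{proof}
\end{lem}

Let $\Lambda=\mathrm{PGL}_2(\F_2[\xi,\xi^{-1}])$ act on the product $X$ of the Bruhat--Tits trees of $\F_2((\xi))$ and $\F_2((\xi^{-1}))$, both of which are cubic. We recall some standard facts (see \cite[II.1.6 and II.2]{Serre}). A vertex of $X$ determines, up to a twist, a vector bundle $\mathcal{O}\oplus\mathcal{O}(h)$ with $h\geq0$ on the projective line. We call $h$ its \emph{height}. The vertices of each height form one $\Lambda$-orbit, and adjacent vertices have heights differing by one. A vertex of height $h\geq1$ has a stabiliser of order $2^{h+1}$, and in each direction it has exactly one neighbour of height $h+1$. In particular, $\Lambda$ is a non-uniform lattice.

The involution $\rho=\left(\begin{smallmatrix}0&1\\ \xi&0\end{smallmatrix}\right)$ inverts an edge of each tree. It therefore acts as a half-turn on a square $C$ of $X$, whose corners have heights $0$ and $1$. The group $\Lambda$ is residually finite, so it has a normal subgroup $M$ of finite index such that the corners of $C$ have trivial stabilisers in $\Lambda_1=\langle\rho\rangle M$. The stabiliser of $C$ in $\Lambda_1$ is then $\langle\rho\rangle$. The closure of each projection of $\Lambda$ contains the infinite simple group $\mathrm{PSL}_2$ over the corresponding field, so the same holds for $\Lambda_1$. As $\rho\in\Lambda_1$, both projections of $\Lambda_1$ are symmetric.

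Colour the edges of each cubic tree properly with labels $c_1,c_2,c_3$, so that all sides of $C$ are labelled $c_1$. The vertex set $V_X$ of $X$ now carries a system of commuting squares, on which $\Lambda_1$ acts by symmetries.

We first suppose that $d_1,d_2\geq8$. Take $\cS_t$ with $n=2$, and let $P_0\leq P$. Put $V=V_X\times D$. The labels $c_i$ act on the first factor, and the labels $p_0,p_1,q$ act on the second. Add $m_1=d_1-6$ horizontal loops and $m_2=d_2-6$ vertical loops. Use the squares of $\cS_t$ on each slice $\{v\}\times D$, and let all other squares be commuting. Now make three changes.
\begin{itemize}
\item[(a)] In each slice of height $0$, switch $p_0$ with $\ell_1$ on $Y_1$, and switch $q$ with $\ell_1$ on $Y_2$.
\item[(b)] For $j\geq1$, twist the vertical loop $\ell_1$ at every point of height $4^j$ by $(\ell_1\ \ell_{i(j)})$, where $i(j)$ runs periodically through $2,\dots,m_1$.
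\item[(c)] For $j\geq1$, twist the horizontal loop $\ell_1$ at every point of height $2\cdot4^j$ in the same way.
\end{itemize}
The group $\Lambda_1\times P_0$ acts on the resulting system $\cS'$. Put $G_0=G(\cS',\Lambda_1\times P_0)$. By Proposition \ref{prop:group}, this is a lattice with
\begin{equation}\label{eq:vol2}
\vol(G_0)=\vol(\Lambda_1)\cdot\frac{2(t^2+1)}{|P_0|},
\end{equation}
and it is transitive on the vertices of each tree. The edges labelled $c_i$ have trivial holonomy. So, as in Lemma \ref{lem:local}, each local action of $G_0$ is transitive on $\{c_1,c_2,c_3\}$ and contains the symmetric group on the remaining labels.

If we only have $d_1,d_2\geq5$, we replace $D$ by a single point. We omit the labels $p_0,p_1,q$ and the change (a), and take $P_0=1$ and $m_i=d_i-3$. Then $\vol(G_0)=\vol(\Lambda_1)$, and the other statements about $G_0$ remain true.

It remains to mix the labels $c_i$ with the others. This requires one more switch. Its squares close up only after we factor out $\rho$, so we make it in the quotient.

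\begin{lem}\label{lem:surgery}
There is a lattice $G$ with $\vol(G)=\vol(G_0)$ whose projections are symmetric, with local actions $\sym{d_1}$ and $\sym{d_2}$. The quotient complexes of groups of $G$ and $G_0$ differ only in squares whose corners have height at most $1$.
\begin{proof}
Choose $u_0\in D$ outside $Y_1\cup Y_2$, or the only point if $D$ has been omitted. The corners of $C\times\{u_0\}$, with the labels $c_1$ and $\ell_1$ in both directions, form a system of commuting squares. Its quotient by $\rho$ is a commuting system $\mathcal{T}$ on two points, which are interchanged by $c_1$ in both directions.

Let $\Pi$ be a plane in $\Delta$ lying over $\mathcal{T}$. The stabiliser in $G_0$ of a vertex of $\Pi$ is a copy of $P_0$. It fixes the labels $c_1$ and $\ell_1$, so it fixes $\Pi$ pointwise. A complement to it in the stabiliser of $\Pi$ is given by the kernel of the map to $P_0$, and this complement acts on $\Pi$ as $G(\mathcal{T},1)$. Hence the stabiliser of $\Pi$ is $P_0\times G(\mathcal{T},1)$.

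Form the quotient complex of groups of $G_0$, using the barycentric subdivision of $\Delta$. The image of $\Pi$ is a subcomplex, on which it is the direct product of $P_0$ with the quotient complex of groups of $G(\mathcal{T},1)$. Let $\mathcal{T}'$ be obtained from $\mathcal{T}$ by switching $c_1$ with $\ell_1$. The two systems have the same edges, so we may replace this subcomplex by the corresponding product for $\mathcal{T}'$.

In the local development at a vertex, each horizontal edge and each vertical edge still span exactly one square. So the link is still the complete bipartite graph $K_{d_1,d_2}$, and the new complex of groups is non-positively curved. It is therefore developable \cite[III.$\mathcal{C}$.4.17]{BH}. Its universal development is a simply connected square complex with horizontal and vertical edges and complete bipartite links, and so it is $\Delta$ (see \cite{BM2,Wise}).

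Let $G$ be the fundamental group of the new complex of groups. We have not changed the graph of groups over the $1$-skeleton. This graph of groups determines the kernel of the action, the covolume, and the vertex orbits on each tree. So $G$ is a lattice with the same covolume as $G_0$, and it is transitive on the vertices of each tree.

The stabiliser of a vertex of $\Gamma_{d_1}$ is the fundamental group of the vertical graph of groups, and it acts on the horizontal labels by holonomy. The holonomy has changed only on the switched vertical edge and the two switched vertical loops, where it was trivial and is now $(c_1\ \ell_1)$. Following a switched edge or loop by a switched loop restores its old holonomy. Hence the new local action contains the old one, together with a transposition of some $c_i$ with a label outside $\{c_1,c_2,c_3\}$. It is therefore $\sym{d_1}$. The same holds for the second tree.
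\end{proof}
\end{lem}

\begin{prop}\label{prop:full}
The projections of $G$ are dense in $\aut{\Gamma_{d_1}}$ and $\aut{\Gamma_{d_2}}$.
\begin{proof}
Let $R\geq1$, and choose $j$ with $4^j-2R>2\cdot4^{j-1}$. Let $z=(x,y)$ be a vertex of height $4^j-R$, and let $g\in G_x$ be the element given by the vertical loop $\ell_1$ at $z$.

The vertices of the row through $z$ within distance $R$ of $z$ have heights between $4^j-2R$ and $4^j$. Exactly one of them, say $w$, has height $4^j$, since at each step only one horizontal edge leads upwards. This vertex is at distance $R$ from $z$. In this range of heights, the only change which involves a loop is the twist (b) at height $4^j$. So at each of these vertices the edge parallel to our loop is again labelled $\ell_1$. Its holonomy is trivial, except at $w$, where it transposes two horizontal loops. Both of these loops lead away from $z$.

Thus $g$ fixes the ball of radius $R$ about $x$ and induces a single transposition on the sphere of radius $R+1$. Lemmas \ref{lem:dense} and \ref{lem:surgery} show that the first projection is dense. For the second we use the height $2\cdot4^j$ and the twists (c).
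\end{proof}
\end{prop}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $\lambda>0$. For large $j$, let $t_j$ be the least positive even integer with $2(t_j^2+1)\geq\lambda n^j$. Then $2(t_j^2+1)/n^j$ tends to $\lambda$. Since $t_j$ grows exponentially with $j$, we have $j\leq t_j/10$ for large $j$. By Lemma \ref{lem:K} and Proposition \ref{prop:sym}, the group $P$ for $t=t_j$ has a subgroup $P_0$ of order $n^j$. By (\ref{eq:vol}), the covolumes of the corresponding lattices of Section \ref{sec:uni} tend to $\lambda$.

In the symmetric case, Lemmas \ref{lem:local} and \ref{lem:irr} give (i). In the alternating case, these lemmas and Theorem \ref{thm:bm} show that the closures of the projections are conjugate to $U_{d_1}$ and $U_{d_2}$. Conjugating the lattice gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
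The required lattices exist by Lemma \ref{lem:surgery} and Proposition \ref{prop:full}. When $d_1,d_2\geq8$ their covolumes are given by (\ref{eq:vol2}), in which $\vol(\Lambda_1)$ is a fixed positive number. These values are dense in $(0,\infty)$, as in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:km}]
Theorem \ref{thm:one}(ii) gives such lattices with covolumes tending to zero. In a uniform lattice $G$ the orders of the finite subgroups are bounded, and the largest of them is at least $1/\vol(G)$. This largest order is an isomorphism invariant, and it tends to infinity along our sequence.
\end{proof}

\end{document}
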